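\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\lc}{\preccurlyeq}
\newcommand{\gc}{\succcurlyeq}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The exponent $5/8$ for $L$-functions on ${\rm GL}(3)$ in the spectral aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hecke cusp form for ${\rm SL}(3,\Z)$ in the generalized principal series, with weight and spectral parameter both of size $T$. We show that $L(1/2,f)\ll T^{5/8+\varepsilon}$. The proof applies to every type at infinity, and it breaks convexity as soon as the smallest Langlands parameter exceeds the power $4/7+\varepsilon$ of the largest.
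\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a cuspidal Hecke eigenform on ${\rm PGL}(3)$ over $\mathbb{Q}$, unramified at all finite places, with Langlands parameters $\mu=(\mu_1,\mu_2,\mu_3)$ at infinity. Next to the spherical Maa{\ss} forms, the main examples are the forms in the generalized principal series. They have a weight $d\geq 2$ and a spectral parameter $r\in i\R$, and
$$\mu=\bigl(\tfrac12(d-1)+r,\ -\tfrac12(d-1)+r,\ -2r\bigr).$$
If all $\mu_j$ have size $T$, the convexity bound for $L(1/2,f)$ is $T^{3/4+\varepsilon}$.

Blomer and Buttcane broke this bound by an amplified fourth moment, first for spherical forms in generic position \cite{BB1} and then, with the exponent $3/4-1/140000$, for the generalized principal series with $|r|\asymp d\asymp T$ \cite{BB2}. Sharma \cite{Sh} improved the spherical result, and Kumar, Mallesham and Singh \cite{KMS} treated spherical forms with two nearby parameters. Nelson's theorem on ${\rm GL}(n)$ \cite{Ne} covers all types at infinity and gives here the exponent $3/4-1/372+\varepsilon$. We obtain the following.

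\begin{theorem}\label{thm1}
Let $f$ be a Hecke cusp form for ${\rm SL}_3(\Z)$ in the generalized principal series with $|r|\asymp d\asymp T$. Then
$$L(1/2,f)\ll_\varepsilon T^{5/8+\varepsilon}.$$
\end{theorem}

The exponent agrees with the one found by Aggarwal, Leung and Munshi \cite{ALM} in the $t$-aspect for a fixed form. Theorem \ref{thm1} is the case $T_0\asymp T$ of a result with no hypothesis at infinity.

\begin{theorem}\label{thm2}
Let $f$ be a cuspidal Hecke eigenform on ${\rm PGL}(3)$ over $\mathbb{Q}$, unramified at all finite places. Put $T=1+\max|\mu_j|$ and $T_0=1+\min|\mu_j|$. Then
$$L(1/2,f)\ll_\varepsilon T^{2/3+\varepsilon}T_0^{-1/24}.$$
\end{theorem}

The conductor has size $T^2T_0$, so this is subconvex for $T_0\geq T^{4/7+\varepsilon}$. In the generalized principal series this is the range $|r|\geq d^{4/7+\varepsilon}$.

We use no amplifier and no trace formula. Suppose that $T_0\asymp T$. We write $L(1/2,f)^3$, roughly, as $T^{15/8}$ times a Rankin--Selberg period $\langle F\E,\varphi\rangle$ of three functions of norm about $1$. Here $\varphi$ is a cusp form, $F$ is a twisted average of a fixed minimal pseudo-Eisenstein series, and $\E$ is a maximal pseudo-Eisenstein series. We then prove $\|F\E\|_2\ll T^\varepsilon$, which plays the role of a sharp sixth moment over $T^{15/4}$ forms. Decoupling bounds $\|F\|_4$, but with the loss of a power of $T$, because the frequencies of $F$ lie on a ruled manifold. We recover this loss by averaging $|F|^2$ over a four-dimensional solvable group that essentially fixes $\E$.

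Applying Cauchy--Schwarz to such periods goes back, on ${\rm GL}(2)$, to Bernstein--Reznikov \cite{BR} and Michel--Venkatesh \cite{MV}, and leads there to the Weyl bound of Blomer, Jana and Nelson \cite{BJN}. On ${\rm GL}(n)$ it was used for long families by Blomer \cite{Bl} and Jana \cite{J}. Our vectors are suggested by the orbit method of Nelson--Venkatesh \cite{NV} and by analytic newvectors \cite{JN}, and the use of pseudo-Eisenstein series follows \cite{Ne}. From Euclidean harmonic analysis we take a theorem of Bourgain and Demeter \cite{BD}, the $L^4$ argument of C\'ordoba and Fefferman, and the separation of high and low frequencies as in \cite{GMW}.

The natural goal is the Weyl bound $T^{1/2+\varepsilon}$, and we do not reach it. It corresponds to a sixth moment over only $T^3$ forms, for which our test vectors are not concentrated enough. Theorem \ref{thm2} also says nothing new for symmetric square lifts, where $r=0$.

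\medskip
\emph{Notation.} We fix a small $\eta>0$, on which implied constants may depend, and put
$$K=T^\eta,\qquad h=K^{-10}.$$
We write $A\lc B$ if $A\ll K^cB$ with an \emph{absolute} constant $c$. A quantity is negligible if it is $O_k(T^{-k})$ for all $k$. Let $G={\rm PGL}_3(\R)={\rm SL}_3(\R)$ and $\Gamma={\rm SL}_3(\Z)$. The Lie algebra $\mathfrak g$ consists of matrices modulo scalars, and $E_{ij}$ are the matrix units. Both $G$ and $\mathfrak g$ act on functions by right translation, and $\Gamma\backslash G$ has volume $1$. Let $U$ be the upper unipotent group and $P\subseteq{\rm GL}_3(\R)$ the stabilizer of the row $(0,0,1)$, with identity component $P^+$.

\section{Wave packets}

\subsection{Parameters}
For $T_0\leq T^{1/2}$, Theorem \ref{thm2} follows from convexity. So we assume that $T_0>T^{1/2}$ and that $T$ is large. Let $\Pi$ be the representation generated by $\bar f$. From now on $\mu$ denotes the parameters of $\Pi$, which changes neither $T$ nor $T_0$. Define $Q,\kappa,R,\B$ by
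$$\mu_1\mu_2\mu_3=(2\pi i)^3Q,\quad \sum_{i<j}\mu_i\mu_j=(2\pi i)^2\kappa Q,\quad R=T_0^{3/4},\quad \B=|Q|^{1/3}R^{-1/2}.$$
By unitarity $Q$ and $\kappa$ are real, and
\begin{equation}\label{sizes}
|Q|\asymp T^2T_0\gg R^4,\qquad \kappa\ll R^{-4/3}.
\end{equation}
As $\eta$ is arbitrary, it suffices to show $L(1/2,f)\lc\B$.

Put $Y_0=E_{22}+\kappa E_{21}$, $Y_1=E_{12}+\kappa E_{11}$, $Y_2=E_{23}$, $Y_3=E_{13}$. The matrices $g=1+\tau Y_0+\alpha Y_1+\beta Y_2+\gamma Y_3$ multiply according to
\begin{equation}\label{law}
gg'=g+g'-1+(\tau'+\kappa\alpha')(\tau Y_0+\alpha Y_1)+(\beta'+\kappa\gamma')(\tau Y_2+\alpha Y_3).
\end{equation}
Those with $\tau=0$ and $1+\kappa\alpha>0$ are denoted by $n=n(\alpha,\beta,\gamma)$. They form a deformation of $U$, on which
$$\Psi(n)=\kappa^{-1}\log(1+\kappa\alpha)+\beta$$
is a homomorphism (for $\kappa=0$ read $\alpha+\beta$).

A \emph{box} is a pair $(X,Z)$ with $1\ll X^2\ll Z\ll\min(X^3,R^2)$. With a box we associate
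$$\lambda=Z/X,\qquad \delta=X^2/Z.$$
By \eqref{sizes} we have $\kappa\lambda\ll1$ and $\kappa X\ll R^{-1/3}$. The box is \emph{good} if
$$\delta\ll h,\qquad \kappa\lambda\ll h,\qquad Z\ll h^3X^3.$$
For $0\leq\theta\ll h$ let $\Omega(\theta,X,Z)$ be the set of $g$ with $\tau\ll\theta$, $\alpha,\beta\ll X$, $\gamma\ll Z$. By \eqref{law} it is stable under products and inverses, up to the implied constants.

\subsection{Definition and basic properties}
Let $\mathcal V$ be a smooth Fr\'echet representation of $G$ or $P^+$. Unless we say otherwise, it is the space of smooth functions on $\Gamma\backslash G$ with bounded derivatives of all orders, including order $0$. We write $\A(X,Z)$ for the class of vectors
\begin{equation}\label{packet}
F=\frac{1}{X\sqrt Z}\int_{\R^3}e(-\Psi(n))\, n\,v\Bigl(\frac\alpha X,\frac\beta X,\frac\gamma Z\Bigr)d\alpha\,d\beta\,d\gamma,
\end{equation}
where $v$ lies in a bounded subset of $C_c^\infty(\R^3,\mathcal V)$. Like an implied constant, this subset is independent of $f$ and of the box, and may be enlarged a bounded number of times. Trivially $\|F\|_\infty\ll X\sqrt Z$.

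Let $\xi(Y)$ be the sum of the entries $(1,2)$ and $(2,3)$ of $Y\in\mathfrak g$, and $\xi_g(Y)=\xi(g^{-1}Yg)$. The lower triangular matrices in $\mathfrak g$ have the basis
$$D_1=\frac{E_{11}}X,\quad D_2=-\frac{E_{33}}X,\quad D_3=\frac{E_{21}}Z,\quad D_4=-\frac{E_{21}+E_{32}}{X^2},\quad D_5=-\frac{E_{31}}{XZ}.$$
Let $|\cdot|_{X,Z}$ be the $\ell^1$-norm on $\mathfrak g$ in the basis $XY_1,XY_2,ZY_3,D_1,\dots,D_5$.

\begin{lemma}\label{basic}
Let $(X,Z)$ be a box and $F\in\A(X,Z)$.

{\rm (a)} We have $nF\in\A(X,Z)$ for $n\in\Omega(0,X,Z)$. If $(X',Z')$ is a box with $X'\leq X$ and $XX'\ll Z'\leq Z$, then
$$F=J^{-1/2}\sum_jn_jF_j,\qquad F_j\in\A(X',Z'),\qquad J=\frac{X^2Z}{X'^2Z'},$$
where the $O(J)$ elements $n_j\in\Omega(0,X,Z)$ have distinct coordinates in $X'\Z\times X'\Z\times Z'\Z$.

{\rm (b)} We have $(Y-2\pi i\xi(Y))F\in|Y|_{X,Z}\,\A(X,Z)$ for $Y\in\mathfrak g$.

{\rm (c)} If $\mathcal V$ consists of the smooth vectors of a unitary representation of $P^+$, then $\|F\|\ll K^3$.
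\end{lemma}

\begin{proof}
(a) Insert a smooth partition of unity into \eqref{packet}, replace $n$ with $n_jn$, and use \eqref{law}.

(b) Write $n^{-1}Yn$ as the sum of a combination of $Y_1,Y_2,Y_3$ and a lower triangular matrix $Y'$. For fixed $v\in\mathcal V$ this gives
\begin{equation}\label{field}
Y(nv)=\mathcal D_Y(nv)+n(Y'v)
\end{equation}
with a vector field $\mathcal D_Y$ such that $\mathcal D_Y\Psi=\xi_n(Y)$. With $A=1+\kappa\alpha$ we find
$$\begin{array}{c|c|c}
Y&\mathcal D_Y&\xi_n(Y)\\ \hline
Y_1&A\partial_\alpha+(\beta+\kappa\gamma)\partial_\gamma&1\\
Y_2&\partial_\beta&1\\
Y_3&\partial_\gamma&0\\
E_{11}&\alpha\partial_\alpha+\gamma\partial_\gamma&\alpha/A\\
E_{33}&-\beta\partial_\beta-\gamma\partial_\gamma&-\beta\\
E_{21}&-\alpha^2\partial_\alpha+\gamma\partial_\beta&\gamma-\alpha^2/A\\
E_{32}&(\alpha\beta-\gamma)\partial_\alpha-\beta^2\partial_\beta-\beta\gamma\partial_\gamma&(\alpha\beta-\gamma)/A-\beta^2\\
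E_{31}&\alpha(\alpha\beta-\gamma)\partial_\alpha-\beta\gamma\partial_\beta-\gamma^2\partial_\gamma&\alpha(\alpha\beta-\gamma)/A-\beta\gamma
\end{array}$$
In the first three rows $Y'=0$, and in the others $Y'$ is $O(1)$, $O(1)$, $O(1+|\alpha|)$, $O(X)$, $O(Z)$. So for each of our eight basis vectors, $Y'$, $\xi_n(Y)-\xi(Y)$ and the field $\mathcal D_Y$ are bounded with all derivatives in the coordinates $(\alpha/X,\beta/X,\gamma/Z)$. For $D_4$ this uses $Z\ll X^3$ and $\kappa\lambda\ll1$. Now integrate by parts.

(c) By (a) it suffices to show $X\sqrt Z\langle F,v'\rangle\ll K^5$ for $v'$ in a bounded subset of $\mathcal V$. This is trivial for $X\leq K$, so let $X>K$. For $Y$ in the Lie algebra of $P$, \eqref{field} gives $\mathcal D_Y\langle nv,v'\rangle=-\langle nv,Yv'\rangle-\langle nY'v,v'\rangle$. We integrate by parts along $\mathcal D_{E_{11}}$ and $\mathcal D_{E_{33}}$ to restrict smoothly to $\alpha,\beta\ll K$, and then along $\mathcal D_{E_{21}}$ to restrict to $\gamma\ll K^3$. In the discarded ranges each step saves a factor $K$. The remaining volume is $O(K^5)$.
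\end{proof}

If $Y$ is lower triangular and $|Y|_{X,Z}\ll1/K$, then (b) and Taylor's formula give
\begin{equation}\label{taylor}
\exp(Y)F\in F+|Y|_{X,Z}\,\A(X,Z)+\text{negligible}.
\end{equation}

\subsection{Frequencies}
Fix a good box, and write $n[p]=n(Xa,Xb,Zc)$ for bounded $p=(a,b,c)$. We say that a function $u$ on $\Gamma\backslash G$ has \emph{frequency $\Delta\in\mathfrak g^*$ with accuracy $\rho$} if
$$\|(Y-2\pi i\Delta(Y))^ku\|_\infty\ll_kT^{O(1)}(\rho|Y|_{X,Z})^k$$
for all lower triangular $Y$ and $k\geq0$, with a power of $T$ independent of $k$. Frequencies add under multiplication and change sign under conjugation. Since Lie derivatives have mean zero, $\int u$ is negligible if $|\Delta(Y)|>K\rho|Y|_{X,Z}$ for one such $Y$.

\begin{lemma}\label{freq}
Let $(X,Z)$ be good.

{\rm (a)} Suppose that $\rho\leq1$ and $(\rho X,\rho Z)$ is a box. If $F\in\A(\rho X,\rho Z)$ and $g\in\Omega(\delta,X,Z)$, then $gF$ has frequency $\xi_g$ with accuracy $\rho$.

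{\rm (b)} Up to errors that are $O(h)$ together with their first derivatives in $p$, we have
$$(\xi_{n[p]}(D_i))_{i=1}^5=(a,\ b,\ c,\ a^2-ab+b^2,\ (a+b)c),\qquad \xi_{n[p]}(Y_0/X)=b-a.$$

{\rm (c)} For $g\in\Omega(h\delta,hX,hZ)$ the functions $p\mapsto(\xi_{gn[p]}-\xi_{n[p]})(D_i)$ have first derivatives $O(h)$.
\end{lemma}

\begin{proof}
Part (b) follows from the table. For a matrix $Y$ put
$$Y^\flat=\diag(\lambda^{-1},1,\lambda)\,Y\diag(\lambda,1,\lambda^{-1}),$$
and let $\mathfrak c$ be the span of $E_{21}+E_{32}$ and $E_{31}$. Checking on a basis, with $\lambda\ll(\rho X)^2$, we see that $|Y|_{\rho X,\rho Z}\ll\rho X\|Y^\flat\|$ for all $Y$, with an extra factor $\delta$ if $Y^\flat\in\mathfrak c$. Now $D_i^\flat\ll1/X$ for $i\leq3$, while $D_4^\flat,D_5^\flat$ lie in $\mathfrak c$ and are $O(1/(X\delta))$. In (a) we have $g^\flat=1+O(\delta)$. Hence $|g^{-1}D_ig|_{\rho X,\rho Z}\ll\rho$, and Lemma \ref{basic}(b) applies. In (c) we have $g^\flat=1+O(h\delta)$, $\partial_pn[p]^\flat\ll\delta$ and $\xi(Y)=\lambda\xi(Y^\flat)$. So the derivatives are $O(\lambda\cdot\delta\cdot h\delta/(X\delta))=O(h)$.
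\end{proof}

\section{$L$-functions}

\subsection{Smooth sums}
Consider the maximum of $|L(s,f)/\cos(s/2)|$ on $1/2\leq\Re s\leq2$. If it is $O(1)$, we are done. Otherwise it is attained at a point $s_0$ with $\Re s_0=1/2$, and $s_0\ll\log T$ by convexity. With $\LL=|L(s_0,f)|$ we have
\begin{equation}\label{max}
L(1/2,f)\ll\LL,\qquad L(s_0+s,f)\ll\LL e^{|s|}\quad(0\leq\Re s\leq1).
\end{equation}
Put
$$\Sm(M)=\int_{(0)}L(s_0+s,f)e^{s^2}M^s\frac{ds}{2\pi i},\qquad\text{so that}\quad L(s_0,f)=\int_0^\infty\Sm(M)\frac{dM}M.$$
By \eqref{max} and the bound $L(s,f)\ll T^\varepsilon$ for $\Re s\geq1+\varepsilon$ from \cite{Li},
\begin{equation}\label{triv}
\Sm(M)\ll\LL,\qquad \Sm(M)\lc M^{1/2}\qquad(M\leq T^{10}).
\end{equation}
A shift to $\Re s=-1$ shows that $M>T^{10}$ contributes $O(1)$ to $L(s_0,f)$. Since all $|\mu_j|\gg T^{1/2}$, the functional equation and Stirling's formula give
$$L(s_0+s,f)=\epsilon\, C^{-s}\,\overline{L(s_0+s,f)}\,(1+O(T^{-1/3}))\qquad(s\in i\R,\ |s|\leq\log T)$$
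for some $|\epsilon|=1$ and $C\asymp|Q|$. Thus $|\Sm(M)|=|\Sm(C/M)|+O(\LL T^{-1/3})$, and
\begin{equation}\label{afe}
\LL\ll1+\int_0^{\sqrt C}|\Sm(M)|\frac{dM}M.
\end{equation}

\subsection{The cusp form}
Let $\psi(x)=e(x_{12}+x_{23})$ on $U$. We take inner products of $\psi$-Whittaker functions over $U\backslash P$. In the coordinates
$$p(y_1,y_2,x)=\diag(y_1y_2,y_2,1)(1+xE_{21})$$
the measure is $|y_1^2y_2|^{-1}dy_1\,dy_2\,dx$. For a generic irreducible unitary representation this inner product is $G$-invariant \cite{Ba}. Moreover every smooth $\psi$-equivariant function on $P$ with compact support modulo $U$ is the restriction of a smooth vector in the Whittaker model \cite[Proposition 5]{Ja2}.

Fix $w\in C_c^\infty(\R)$ with $w\geq0$ and $\int w=1$, and a non-negative $\chi\in C_c^\infty((1/2,2))$ that equals $1$ near $1$. For smooth $k$ with bounded support in the first variable put
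$$I[k](y)=R^{-1/2}\int k(\alpha/R,y)\,e\bigl(y\alpha-\Psi(n(\alpha,0,0))\bigr)d\alpha.$$
Plancherel's formula and the fundamental theorem of calculus in the second variable give
\begin{equation}\label{planch}
\|I[k]\|_{L^2[1/2,2]}\ll\|k\|_\infty+\|\partial_yk\|_\infty.
\end{equation}
Let $\omega=I[w]$. In $L^2(\R)$ we have $\|\omega\|\asymp1$ and $\|\omega^{(j)}\|\ll R^j$. The phase has derivative $y-(1+\kappa\alpha)^{-1}$, so one integration by parts gives
\begin{equation}\label{omega}
\|(y-1)\omega\|\ll R^{-1/3},\qquad \Bigl\|\Bigl(y-1+\frac{\kappa y\partial_y}{2\pi i}\Bigr)(\chi\omega)\Bigr\|\ll\frac1R.
\end{equation}
We define $W$ in the Whittaker model of $\Pi_\infty$ by
$$W(p(y_1,y_2,x))=KR^{3/2}(\chi\omega)(y_1)\,w(KR(y_2-1))\,w(KR^2x).$$
Let $\varphi\in\Pi$ be the cusp form whose Whittaker function is $W$ at infinity and the normalized spherical one at all finite places. By Rankin--Selberg theory \cite{JS} and \cite[Theorem 2]{Li},
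\begin{equation}\label{norm}
\|\varphi\|_2^2\asymp L(1,f,{\rm ad})\|W\|^2\lc1.
\end{equation}
For $u\in\R^2$ put $l_u=1+u_1E_{31}+u_2E_{32}$. We shall consider the range
\begin{equation}\label{patch}
u_1\ll hR/|Q|,\qquad u_2\ll hR^2/|Q|.
\end{equation}

\begin{lemma}\label{newvector}
In the range \eqref{patch} we have $\|l_uW-e(Q(u_1-\kappa u_2))W\|\ll K^{-7}$.
\end{lemma}

\begin{proof}
The Capelli elements of degrees $2$ and $3$ act on $\Pi_\infty$ by $(2\pi i)^2\kappa Q$ and $(2\pi i)^3Q$. Their leading terms are the sum of the principal $2\times2$ minors and the determinant of the matrix $(E_{ij})$, and all their terms have weight zero. We order each monomial with the upper triangular factors on the left and evaluate at $p(y_1,y_2,0)$. Then $E_{12},E_{23},E_{13}$ become $2\pi iy_1,2\pi iy_2,0$, and $E_{11},E_{33}$ become $y_1\partial_{y_1},-y_2\partial_{y_2}$. Apply this to $(1+xE_{21})W$, and use the first identity to eliminate $E_{23}E_{32}$ from the second. At $p(y_1,y_2,x)$ we obtain
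\begin{align*}
2\pi iy_2(E_{32}+xE_{31})W&=-(2\pi i)^2\kappa QW+P_2W,\\
(2\pi i)^2y_1y_2E_{31}W&=(2\pi i)^2Q\bigl(2\pi i-\kappa y_1\partial_{y_1}+c\kappa\bigr)W+P_3W.
\end{align*}
Here $c$ is an absolute constant, and $P_k$ is a fixed polynomial of degree at most $k$ in $y_1\partial_{y_1}$, $y_2\partial_{y_2}$ and $y_1\partial_x$, the last counted with degree $2$. Thus $\|P_kW\|\ll(KR)^k$. From \eqref{sizes}, \eqref{omega} and the support of $W$ we conclude
$$\|(E_{31}-2\pi iQ)W\|\ll K^3|Q|/R,\qquad \|(E_{32}+2\pi i\kappa Q)W\|\ll K^2|Q|/R^2.$$
The lemma follows by unitarity on integrating along $t\mapsto l_{tu}$.
\end{proof}

\subsection{The minimal Eisenstein series}
Fix $b\in C_c^\infty(U)$ with $\int b\bar\psi=1$, and let $w_0$ be the long Weyl element. For $\nu\in\mathbb C^3$ with sum zero, let $b_\nu$ be the vector in the normalized principal series $\sigma_\nu={\rm Ind}(|\cdot|^{\nu_1},|\cdot|^{\nu_2},|\cdot|^{\nu_3})$ with $b_\nu(w_0x)=b(x)$ for $x\in U$. Its Jacquet integral $W_\nu$ satisfies $W_\nu(1)=1$. With $\Gamma_\infty$ the upper triangular subgroup of $\Gamma$, put
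$$\phi(g)=\int_{\Re\nu=(2,0,-2)}e^{\nu_1^2+\nu_2^2+\nu_3^2}\det\bigl(K^{(i+j-4)\nu_j}\bigr)_{i,j}\prod_{i<j}\zeta(1+\nu_i-\nu_j)\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}b_\nu(\gamma g)\,d\nu.$$
The determinant cancels the poles of the zeta factors, so for each $\gamma$ we may shift the contour freely. Let $H(\gamma g)$ be the largest of the diagonal Iwasawa coordinates of $\gamma g$ and their inverses. Then the term $\gamma$ and each of its derivatives is $\ll_kK^{O(k)}H(\gamma g)^{-k}$ for $k\geq1$. There are $O(N^{O(1)})$ terms with $H(\gamma g)\leq N$, uniformly in $g$: if there is one, neither $\Z^3g$ nor its dual has a non-zero vector shorter than $1/N$. Hence $K^{-c}\phi$ lies in a bounded subset of $\mathcal V$ for an absolute $c$.

Define $F^*$ and $W_\nu^*$ by \eqref{packet} with $(X,Z)=(R,R^2)$ and $v=(w\otimes w\otimes w)\phi$, respectively $v=(w\otimes w\otimes w)W_\nu$. Put
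$$\mathfrak a(u)=\frac{Q^2}{h^2R^3}\,e(Q(u_1-\kappa u_2))\,w\Bigl(\frac{Q(u_1-\kappa u_2)}{hR}\Bigr)w\Bigl(\frac{Qu_2}{hR^2}\Bigr),$$
which is supported in the range \eqref{patch}, and
$$\mathcal Z(s,\nu)=\int_{\R^2}\mathfrak a(u)\,\bigl\langle|\det|^{s-1}l_uW_\nu^*,\ l_uW\bigr\rangle\,du.$$

\begin{lemma}\label{local}
Let $c_0=\int\chi|\omega|^2\asymp1$. For $\Re\nu=0$ and $\Re s=1/2+\eta/100$ we have $K\mathcal Z(s,\nu)=c_0+O(1/K)$, with polynomial dependence on $s$ and $\nu$.
\end{lemma}

\begin{proof}
In this proof all bounds are polynomial in $s,\nu$. The Jacquet integral on $\sigma_\nu$ is a fixed multiple of an isometry \cite[Appendix A]{FLO}. Since $\sigma_\nu$ is tempered, its Whittaker functions satisfy
$$W'(p(y_1,y_2,0)k)\ll_{\varepsilon,j}|y_1y_2|^{1-\varepsilon}(1+|y_1|+|y_2|)^{-j}\qquad(k\in{\rm O}(3))$$
up to a Sobolev norm of $W'$, see \cite[Section 5]{JN}. So multiplication by $|\det|^{s-1}$ sends smooth vectors of $\sigma_\nu$ continuously to smooth vectors of $L^2(U\backslash P,\psi)$. By Lemma \ref{basic}(c), every $W'$ in the class $\A(R,R^2)$ for $\sigma_\nu$ has $\||\det|^{s-1}W'\|\ll K^3$. Now Lemma \ref{newvector} and \eqref{taylor} with $Y=u_1E_{31}+u_2E_{32}$ give
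$$\mathcal Z(s,\nu)=\langle|\det|^{s-1}W_\nu^*,W\rangle+O(K^{-4}).$$
For $W'$ as above, $W'(p(y,1,0))$ is of the form $R^{3/2}I[k](y)$, so its norm in $L^2[1/2,2]$ is $O(R^{3/2})$ by \eqref{planch}. Applying \eqref{taylor} to the two factors of $p(1,y_2,x)$, we may therefore put $y_2=1$, $x=0$ in $W_\nu^*$, and find
$$K\mathcal Z(s,\nu)=\int I[k_\nu](y)\chi(y)\overline{\omega(y)}\,dy+O(1/K),$$
where $k_\nu(a,y)=w(a)y^{s-3}W_\nu(p((1+\kappa Ra)y,1,0))$. As $W_\nu(1)=1$, we can write $k_\nu=w(a)(1+(y-1)k_1(y)+\kappa Rk_2(a,y))$ with $k_1,k_2$ bounded in $C^1$. By \eqref{planch} and \eqref{omega}, $I[k_\nu]=\omega+O(R^{-1/3})$ in $L^2[1/2,2]$.
\end{proof}

\subsection{The basic inequality}
For functions on $(0,\infty)$ put
$$\mathcal Tk(z)=(1+K^{-1})k(z)-Kk(Kz)-K^{-2}k(z/K).$$
This multiplies $\int k(z)z^{3s}dz/z$ by $(1-K^{1-3s})(1-K^{3s-2})$. In particular
\begin{equation}\label{moments}
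\int_0^\infty\mathcal Tk(z)\,dz=\int_0^\infty\mathcal Tk(z)\,z\,dz=0.
\end{equation}
Given $\B^2\lc M\lc|Q|^{1/2}$, we introduce on rows $v\in\R^3$ the coordinates
\begin{equation}\label{coord}
x_1=\frac{Q(v_1-\kappa v_2)}M,\qquad x_2=\frac{Qv_2}{hR^2M},\qquad x_3=\frac{v_3}M.
\end{equation}
Then $dv=V^3dx$, where $V^3=hR^2M^3/Q^2$ satisfies $R^{-1}\lc V^3\lc1$. We call
\begin{equation}\label{adm}
\E(g)=\frac1{\sqrt{hRV^3}}\sum_{\substack{v\in\Z^3g\\ v_3>0}}e\Bigl(\frac{x_1}{x_3}\Bigr)(\mathcal Tk)\Bigl(x_3,\frac{x_1}{hRx_3},\frac{x_2}{x_3}\Bigr)\qquad(g\in{\rm SL}_3(\R))
\end{equation}
\emph{admissible} if $k$ lies in a bounded subset of $C_c^\infty((0,\infty)\times\R^2)$. Here $\mathcal T$ acts on the first variable.

Now let $\B^2\leq M\leq\sqrt C$. Put $\mathfrak r=\mathcal T[z^{-3s_0}\exp(-\frac34\log^2(z/M))]$ and
$$\E^*(g)=\sum_{v\in\Z^3g,\ v_3>0}\mathfrak r(v_3)\,\mathfrak a(v_1/v_3,v_2/v_3).$$
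We apply Mellin inversion to $\mathfrak r$ and, for large $\Re s$, the Rankin--Selberg unfolding for ${\rm GL}(3)\times{\rm GL}(3)$ \cite{JS,Ja1}. The finite places contribute $\prod_jL(s+\nu_j,f)$ and the infinite place $\mathcal Z(s,\nu)$. We move first to $\Re\nu=0$ and then to $\Re s=1/2+\eta/100$, crossing no poles. In the variables $s_j=s-s_0+\nu_j$ the period $\int\bar\varphi F^*\E^*$ becomes a non-zero absolute constant times
\begin{multline*}
\int_{\Re s_j=\eta/100}\det\bigl(K^{(i+j-4)s_j}\bigr)\prod_{j=1}^3\Bigl(L(s_0+s_j,f)e^{s_j^2}M^{s_j}\Bigr)\\
\times(1-K^{1-3s})(1-K^{3s-2})\mathcal Z(s,\nu)\,ds_1\,ds_2\,ds_3.
\end{multline*}
By Lemma \ref{local} the factors in the second line have product $K^{-1}(c_0+O(K^{-1/3}))$. The main term gives a Hankel determinant in the sums $\Sm$, and we estimate the error by \eqref{max}.

On the other hand, we decompose the Gaussian in $\mathfrak r$ dyadically. The pieces outside $[M/K,MK]$ contribute negligibly to $\|\E^*\|_2$. The others are admissible series times coefficients of total size $\lc\B^3$. So Cauchy--Schwarz and \eqref{norm} give, with an absolute $c$,
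\begin{equation}\label{hankel}
\det\bigl(\Sm(MK^{i+j-4})\bigr)_{1\leq i,j\leq3}\ll K^c\B^3\bigl(1+\sup\|F\E\|_2\bigr)+K^{-1/4}\LL^3,
\end{equation}
where the supremum is over $F\in\A(R,R^2)$ and admissible $\E$.

\section{Analysis of the wave packets I}

We use \cite[Theorem 1.1]{BD} in the following form. Let $G_j$ be functions whose Fourier transforms are supported within $O(K^{-2})$ of boundedly overlapping caps of diameter $O(1/K)$ on a bounded part of the surface $(x,c,xc)$. Then
$$\Bigl\|\sum G_j\Bigr\|_4^4\ll K^{2+\varepsilon}\sum\|G_j\|_4^4.$$
For a parabola the same holds with $K^{1+\varepsilon}$. By Fubini's theorem both statements extend to cylinders over these sets.

Every box with $X\geq h^{-10}$ can be split by Lemma \ref{basic}(a) into $J\lc1$ translates of a good box. Indeed, take $(X,h^3Z)$ if $\delta\leq h^4$ and $(hX,Z)$ otherwise.

\begin{lemma}\label{fourth}
For every box and $F\in\A(X,Z)$ we have $\|F\|_4^4\lc\lambda$.
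\end{lemma}

\begin{proof}
This is trivial for $X\lc1$, so we may assume that the box is good. Let $m\in\{K,K^2\}$ and split $F=J^{-1/2}\sum n_jF_j$ with $F_j\in\A(X/K,Z/(Km))$ and $J=K^3m$. We claim that
\begin{equation}\label{step}
\|F\|_4^4\ll K^\eta m\max_j\|F_j\|_4^4+1.
\end{equation}
Fix a Schwartz function $\phi_0\neq0$ on $\R^5$ with compactly supported Fourier transform, and for $g\in\Gamma\backslash G$ put
$$G_j(t)=\phi_0(t/K^8)\,(n_jF_j)\Bigl(g\exp\sum_{i=1}^5t_iD_i\Bigr).$$
Split $F_j$ further into translates of elements of $\A(hX,hZ)$. By Lemma \ref{freq}(a) and Taylor's formula, $G_j$ is then a sum of terms $\phi_0(t/K^8)e(\sum t_i\xi_n(D_i))$ times polynomials in $t$, up to a negligible error in $L^4$. By Lemma \ref{freq}(b), this sum has Fourier support within $O(K^{-8})$ of the part of
$$(a,\ b,\ c,\ \tfrac14(x^2+3y^2),\ xc),\qquad x=a+b,\quad y=a-b,$$
that lies over a cell of sides $O(1/K)$, $O(1/K)$, $O(1/(Km))$ around the point belonging to $n_j$.

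We first decouple into squares of side $1/K$ in $(x,c)$, at the cost $K^{2+\varepsilon}$. On such a square $x^2$ is affine up to $O(K^{-2})$, so we can decouple into intervals of length $1/K$ in $y$, at the cost $K^{1+\varepsilon}$. This leaves groups of $O(m)$ functions whose $c$-frequencies lie in boundedly overlapping intervals of equal length. When we expand the fourth power, three indices determine the fourth up to $O(1)$ choices, so these groups are separated at the cost $m^2$. Altogether $\|\sum G_j\|_4^4\ll K^{3+\eta}m^2\sum\|G_j\|_4^4$ up to a negligible error. Integration over $g$ gives \eqref{step}.

The step divides $\lambda$ by $m$. The new box is good if we choose $m=K$ when $Z\leq h^3X^3/K$, or $m=K^2$ when $\delta\leq h/K$. If neither is possible, then $X\leq K^2h^{-4}$. So we reach the trivial range after at most $1/\eta$ steps, and the factors $K^\eta$ accumulate to at most $K$.
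\end{proof}

\section{Analysis of the wave packets II}

\subsection{Statement of the result}
Let $(L,L')$ be a box and $0<\theta\leq h$. An \emph{average over} $\Omega=\Omega(\theta,L,L')$ is an operator
$$\Av u=\frac1{\theta L^2L'}\int k\Bigl(\frac\tau\theta,\frac\alpha L,\frac\beta L,\frac\gamma{L'}\Bigr)\,gu\ d\tau\,d\alpha\,d\beta\,d\gamma$$
with $k$ in a bounded subset of $C_c^\infty(\R^4)$. By \eqref{law}, $u\mapsto\Av(g_0u)$ is again an average over $\Omega$ if $g_0\in\Omega$. So translations from $\Omega$ can be ignored under $\Av$.

\begin{lemma}\label{variance}
Let $F\in\A(hR,R^2)$ and let $\Av$ be an average over $\Omega(h,R,R^2)$. Then $\Av|F|^2=\sum_X\varrho_X$, where $X$ takes $O(1)$ values in $[R^{2/3},R]$ and
$$\|\varrho_X\|_2^2\lc R/X,\qquad \|E_{33}^k\varrho_X\|_\infty\ll_kT^{10}X^k\quad(k\geq0).$$
\end{lemma}

The proof occupies the rest of this section. We suppress negligible errors.

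\subsection{Elementary products}
Let $(X,Z)$ be good. An \emph{elementary product} at $(X,Z)$ is a function
$$u=(n[p]F)\,\overline{F'},\qquad F,F'\in\A(hX,hZ),\quad p=(a,b,c)\ll1.$$
It has frequency $\xi_{n[p]}$ with accuracy $h$, and $\|u\|_2^2\lc\lambda$ by Lemma \ref{fourth}. We call it \emph{horizontal} if $|a|+|b|\gg K^{-1}$ and \emph{vertical} if $|c|\gg K^{-2}$.

Such products arise as follows. Let $F,F'\in\A(X,Z)$, and let $(X',Z')$ be one of
\begin{equation}\label{three}
(X/K,Z),\qquad(X,Z/K^2),\qquad(X/K,Z/K^2).
\end{equation}
Split both factors of $F\overline{F'}$ by Lemma \ref{basic}(a). The $O(J)$ pairs of grid points that are at most a large constant number of steps apart form the \emph{near part}. It is a combination of translates of products $F_1\overline{F_2}$ with $F_1,F_2\in\A(X',Z')$, and the coefficients have total size $O(1)$. After one more splitting, the remaining \emph{far part} is a combination of translates of elementary products at $(X,Z)$, with coefficients of total size $\lc1$. These are horizontal in the first case of \eqref{three}, vertical in the second, and one or the other in the third. We only ever iterate on near parts, so powers of $K$ do not accumulate.

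The left-invariant field of $Y_0$ is $(1+\tau)\partial_\tau+\alpha\partial_\alpha$, and $|Y_0|_{X,Z}\ll X$. Integrating by parts, we see that for a function $u$ of frequency $\Delta$ with accuracy $\rho$,
\begin{equation}\label{kill}
\Av u\text{ is negligible if }\theta\rho X\geq1\text{ and }|\Delta(Y_0)|\gg K\rho X.
\end{equation}

\begin{lemma}\label{gain}
Let $u$ be an elementary product at $(X,Z)$, where $X\leq L$, $Z\leq L'$, and let $\Av$ be an average over $\Omega(\theta,L,L')$. Let $\mathcal U$ be the supremum of $\|\Av_0u\|_2^2$ over averages $\Av_0$ over $\Omega_0=\Omega(\min(\theta,h\delta),hX,hZ)$. Then $\|\Av u\|_2^2\ll\mathcal U$, and moreover:

{\rm (a)} if $u$ is vertical, then $\|\Av u\|_2^2\lc\dfrac{\delta X}{\theta L}\,\mathcal U$;

{\rm (b)} if $u$ is horizontal and $\theta hX\geq1$, then $\|\Av u\|_2^2\lc\dfrac\lambda L\,\mathcal U$.
\end{lemma}

\begin{proof}
In $\Av u$ substitute $g=n(\alpha,0,\gamma)\,q\,g_0$ with $q=1+\tau Y_0+\beta Y_2$, and average smoothly over the extra variable $g_0\in\Omega_0$. By the triangle inequality in $\alpha,\gamma$ it suffices to bound
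\begin{equation}\label{axb}
\Bigl\|\frac1{\theta L}\int_{\tau\ll\theta,\ \beta\ll L}q\,u_q\,d\tau\,d\beta\Bigr\|_2^2,
\end{equation}
where each $u_q$ is an average of $u$ over $\Omega_0$. This gives the first claim.

By Lemma \ref{freq}(a),(c), each $u_q$ has frequency $\Delta=\xi_{n[p]}$ with accuracy $h$. Opening the square leads to inner products $\langle qu_{q_1},u_{q_2}\rangle$ with $q=q_2^{-1}q_1=1+\tau Y_0+\beta Y_2$. For $B\in\{E_{31},E_{32},E_{21}+E_{32}\}$ both $Y=qB$ and $q^{-1}Yq=Bq$ are lower triangular. Integrating by parts along $Y$, we see that the inner product is negligible unless
\begin{equation}\label{test}
\Delta(Bq-qB)\ll Kh\,(|Bq|_{X,Z}+|qB|_{X,Z}).
\end{equation}
The products in question are
\begin{align*}
qE_{31}&=E_{31}+\beta E_{21},& E_{31}q&=E_{31},\\
qE_{21}&=(1+\tau)E_{21},& E_{21}q&=E_{21},\\
qE_{32}&=E_{32}+\beta E_{22},& E_{32}q&=(1+\tau)E_{32}+\kappa\tau E_{31}+\beta E_{33},
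\end{align*}
and $\Delta$ is given by Lemma \ref{freq}(b).

(a) For $B=E_{31}$, \eqref{test} says $\beta Zc\ll Kh(XZ+|\beta|Z)$, so $\beta\ll X$. Then $B=E_{21}+E_{32}$ gives $\tau Zc\ll X^2+Kh|\tau|Z$, so $\tau\ll K^2\delta$. Thus only a proportion $\lc\delta X/(\theta L)$ of the pairs $(q_1,q_2)$ contributes to \eqref{axb}.

(b) By \eqref{kill} we may assume $a-b\ll Kh$. Then $\Delta(E_{33}-E_{22})=X(a-2b+O(h))$ has size $\gg X/K$. For $B=E_{32}$, \eqref{test} gives $\beta X/K\ll Z+Kh|\beta|X$, so $\beta\ll K\lambda$.
\end{proof}

\subsection{A general bound}

\begin{lemma}\label{general}
Let $(X,Z)$ be a box with $X\leq L$, $Z\leq L'$, let $F,F'\in\A(X,Z)$, and let $\Av$ be an average over $\Omega(\theta,L,L')$. Then
$$\|\Av(F\overline{F'})\|_2^2\lc\frac1\theta\Bigl(1+\frac{X^2}L\Bigr).$$
\end{lemma}

\begin{proof}
This is trivial for $X\leq h^{-10}$. Otherwise $|F\overline{F'}|$ is majorized by $\lc1$ translates of functions $|F_j|^2$ belonging to a good box. So we may assume that $(X,Z)$ is good. We pass repeatedly to the near part. While $\delta\leq h/K^2$ we use the second choice in \eqref{three}. Afterwards we use the third choice, which preserves $\delta\gc1$, as long as $X>h^{-10}/\theta$. There are $O(1)$ steps, and all boxes are good. The last box has $\lambda=X/\delta\lc1/\theta$, so Lemma \ref{fourth} bounds the last near part.

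To the far parts we apply Lemma \ref{gain} with $\mathcal U\lc\lambda$. A vertical product contributes $\lc\delta X\lambda/(\theta L)=X^2/(\theta L)$. Other products occur only when $\delta\gc1$. They are horizontal and contribute $\lc\lambda^2/L\lc X^2/L$.
\end{proof}

\subsection{Horizontal products}
For horizontal products the bound $\mathcal U\lc\lambda$ can be improved.

\begin{lemma}\label{cordoba}
Let $u$ be a horizontal elementary product at $(X,Z)$, and let $\Av_0$ be an average over $\Omega(h\delta,hX,hZ)$. Then $\|\Av_0u\|_2^2\lc\delta^{-2}$.
\end{lemma}

\begin{proof}
Put $\rho=(Z/X^3)^{1/2}\ll h^{3/2}$, so that $(\rho X,\rho Z)=(\lambda^{1/2},\lambda^{3/2})$ is a box. By Lemma \ref{basic}(a),
$$u=J^{-1}\sum_{j,k}G_j\overline{G'_k},\qquad G_j\in n[p_j]\A(\rho X,\rho Z),\quad G'_k\in n[p'_k]\A(\rho X,\rho Z).$$
Here the $O(J)$ points $p_j=p+O(h)$ are $\gg\rho$ apart, and so are the points $p_k'=O(h)$. Write $\ell(p)=\xi_{n[p]}(Y_0/X)$. Since $h\delta\rho X=h/\rho\geq1$, \eqref{kill} lets us keep only the pairs with $\ell(p_j)-\ell(p'_k)\ll K\rho$. If such a pair exists, then $a-b\ll h$ and hence $|a+b|\gg1/K$.

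Opening the square, we obtain for each pair $g_1,g_2$ in the two averages a sum of terms
$$J^{-2}\int_{\Gamma\backslash G}g_1G_j\cdot\overline{g_1G'_k}\cdot\overline{g_2G_l}\cdot g_2G'_m.$$
By Lemma \ref{freq}(a) such a term is negligible unless
$$(\xi_{g_1n[p'_k]}+\xi_{g_2n[p_l]})(D_i)=(\xi_{g_1n[p_j]}+\xi_{g_2n[p'_m]})(D_i)+O(K\rho)\qquad(2\leq i\leq5).$$
Thus $(j,m)$ determines up to $O(K\rho)$ six functions of $(p_l,p'_k)$, namely these four left-hand sides, $\ell(p_l)$ and $\ell(p'_k)$. By Lemma \ref{freq}(b),(c), their differential is everywhere within $O(h)$ of the fixed linear map that sends $(\dot a,\dot b,\dot c,\dot a',\dot b',\dot c')$ to
$$\bigl(\dot b+\dot b',\ \ \dot c+\dot c',\ \ (2a-b)\dot a+(2b-a)\dot b,\ \ c(\dot a+\dot b)+(a+b)\dot c,\ \ \dot b-\dot a,\ \ \dot b'-\dot a'\bigr).$$
This map has determinant $\pm(a+b)^2$, so its inverse is $O(K^2)$. As $K^2h$ is small, $(j,m)$ leaves $\lc1$ choices for $(k,l)$. By symmetry the converse holds too.

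We bound the integrand by $|g_1G_j|^2|g_2G'_m|^2+|g_1G'_k|^2|g_2G_l|^2$ and then integrate over $g_1,g_2$. This gives
$$\|\Av_0u\|_2^2\lc\sup\bigl\|\Av_1|F''|^2\bigr\|_2^2,$$
where $F''\in\A(\lambda^{1/2},\lambda^{3/2})$ and $\Av_1$ is an average over $\Omega(h\delta,X,Z)$. By Lemma \ref{general} this is $\lc\delta^{-1}(1+\lambda/X)\ll\delta^{-2}$.
\end{proof}

\subsection{Proof of Lemma \ref{variance}}
The boxes $(X,R^2)$ with $h^{-1}R^{2/3}\leq X\leq hR$ are good. Starting from $|F|^2$ and $X=hR$, we pass to the near part with the first choice in \eqref{three} for as long as we stay in this range. Let $\varrho_X$ be $\Av$ of the far part at the step $X\to X/K$. For the last value of $X$, let it be $\Av$ of the remaining near part.

Each $\varrho_X$ is a superposition of functions $g(F_1\overline{F_2})$ with $g\in\Omega(h,R,R^2)$ and $F_1,F_2\in\A(X,R^2)$, or, being a difference of two successive near parts, $F_1,F_2\in\A(X/K,R^2)$. We have $g^{-1}E_{33}g=E_{33}+O(R)Y_2+O(R^2)Y_3$, which has norm $O(X)$ for either box. So Lemma \ref{basic}(b) gives the bound for $E_{33}^k\varrho_X$.

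For the last $X$ we have $X\lc R^{2/3}$, and Lemma \ref{general} gives $\|\varrho_X\|_2^2\lc R^{1/3}\lc R/X$.

For any other $X$, the far part is a combination, of total size $\lc1$, of translates of functions
\begin{equation}\label{sep}
(n[p]F_1)\overline{F_2},\qquad F_1,F_2\in\A(hX,Z),\quad |a|+|b|\gg1/K,
\end{equation}
with $Z=R^2$. While $X^2/Z\leq h/K^2$, we split $F_1,F_2$ in the variable $\gamma$ alone into pieces of length $Z/K^2$. This does not change $(a,b)$. The pairs at $\gamma$-distance $O(Z/K^2)$ give functions \eqref{sep} for $(X,Z/K^2)$, with coefficients of total size $O(1)$. The other pairs give elementary products at $(X,Z)$ that are both horizontal and vertical. By Lemmas \ref{gain}(a) and \ref{cordoba} these satisfy
$$\|\Av u\|_2^2\lc\frac{\delta X}R\,\delta^{-2}=\frac Z{XR}\leq\frac RX.$$
After $O(1)$ steps we have $\delta\gc1$. Then \eqref{sep} splits into $\lc1$ horizontal elementary products, and $\|\Av u\|_2^2\lc1$ for each of them by Lemmas \ref{gain} and \ref{cordoba}. \qed

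\section{The maximal Eisenstein series}

We need two classical facts. By the mean value formula of Siegel and Rogers \cite{Ro}, the sum of a non-negative function over the non-zero vectors of $\Z^3g$, or over linearly independent pairs of them, has mean value equal to the Lebesgue integral of the function. Secondly, the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$ is tempered under each root subgroup ${\rm SL}_2(\R)$, see \cite[Chapter V.3]{HT}. For $u_t=1-tE_{31}$ this gives
\begin{equation}\label{mix}
\langle u_t\phi_1,\phi_2\rangle=\int\phi_1\int\bar\phi_2+O\bigl((1+|t|)^{-1+\varepsilon}\|\phi_1\|_{\rm Sob}\|\phi_2\|_{\rm Sob}\bigr)
\end{equation}
with a fixed $L^2$-Sobolev norm.

\begin{lemma}\label{eis}
Let $\E$ be admissible. After changing $\E$ by a function of $L^2$-norm $O(T^{-10})$, we have $|\E|^2=\Theta_0+\sum_N\Theta_N$, where $N$ runs dyadically over $K^2\leq N\ll R$ and the following holds.

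{\rm (a)} $\|\Theta_N\|_2^2\lc(N+R^{1/2})/R$.

{\rm (b)} $\int\varrho\,\Theta_N\ll_kT^{O(1)}N^{-k}\sum_{j\leq k}\|E_{33}^j\varrho\|_\infty$ for $\varrho\in\mathcal V$ and $k\geq0$, with a power of $T$ independent of $k$.

{\rm (c)} $|\Theta_0|\lc1+\mathcal N+|\Theta'|$, where $\|\Theta'\|_2^2\lc1/R$, and $RV^3\mathcal N(g)$ is the number of primitive vectors $z(u_1,u_2,1)\in\Z^3g$ with $0<z\ll K^2M$ and $u$ in the range \eqref{patch}.
\end{lemma}

\begin{proof}
The substitution \eqref{coord} is $1/V$ times an element of ${\rm SL}_3(\R)$ commuting with $E_{33}$. After a translation we may thus assume $x=v/V$. Put $H=hR$. Inserting $1=\int w(x_1/x_3-t)\,dt$ into \eqref{adm}, we obtain
$$\E=H^{-1/2}\int_{t\ll H}e(t)\,u_t\E_t\,dt,\qquad \E_t(g)=V^{-3/2}\sum_{v\in\Z^3g}(\mathcal Tk_t)\Bigl(x_3,\frac{x_1}{x_3},\frac{x_2}{x_3}\Bigr),$$
with $k_t$ in a bounded subset of $C_c^\infty((0,\infty)\times\R^2)$. The functions $H\partial_t\E_t$ and the Lie derivatives of $\E_t$ have the same shape, so the following estimates apply to them too.

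\emph{Step 1: the size of $\E_t$.} Let $m_1\leq m_2\leq m_3$ be the successive minima of $\Z^3g$. Only vectors $v\ll KV$ contribute to $\E_t$, and by \eqref{moments} the summand has integral zero on every line and plane through the origin. If $m_2>K^2V$, only one line contributes, and Poisson summation shows that the sum is $\lc1$. If $m_2\leq K^2V$ and $m_3>K^3V$, only one plane contributes. Its dual lattice has minimum $\gg1/m_2$, so by Poisson summation the sum is
$$\lc\frac{V^2}{m_1m_2}\Bigl(\frac{m_2}V\Bigr)^3\lc\frac{m_2}{m_1}.$$
If $m_3\leq K^3V$, then $m_1\gc1$ and there are $\lc1$ terms.

The set where $m_1\asymp A_1$, $m_2\asymp A_2$ has volume $O(A_1^4A_2^2)$. So, within the permitted error, we can multiply $\E_t$ by a smooth cutoff to $m_1\gg T^{-100}$ with bounded derivatives. Then $|\E_t|^2\lc\mathcal P+\mathcal R$, where
\begin{align*}
\mathcal P&=V^{-3}\,\#\{v\in\Z^3g\text{ primitive}:\ x_1,x_2\ll x_3,\ 0<x_3\ll K^2\},\\
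\mathcal R&=V^{-3}(m_2/m_1)^2\,\mathbf 1(m_1\gg T^{-100},\ m_2\ll K^3V).
\end{align*}
We have $\|\mathcal R\|_2\lc1$, and the mean value formula gives $\int\mathcal P\lc1$ and $\|\mathcal P\|_2^2\lc V^{-3}\lc R$. After enlarging the constants and convolving with a fixed bump function on $G$, these bounds hold for the Sobolev norms. For $K\leq|t|\ll H$ the vectors counted by $\mathcal P$ and $u_t\mathcal P$ are never parallel, so $\int\mathcal P\cdot u_t\mathcal P\lc1$. With \eqref{mix} for the mixed terms, we get
\begin{equation}\label{pair}
\int|u_{t_1}\E_{t_1}|^2|u_{t_2}\E_{t_2}|^2\lc1+\frac{R^{1/2}}{|t_1-t_2|}\qquad(|t_1-t_2|\geq K).
\end{equation}

\emph{Step 2: the decomposition.} With a smooth dyadic partition of unity $\chi_1$ put
$$\Theta_N=H^{-1}\iint\chi_1\Bigl(\frac{t_1-t_2}N\Bigr)e(t_1-t_2)\,u_{t_1}\E_{t_1}\,\overline{u_{t_2}\E_{t_2}}\,dt_1\,dt_2,$$
and let $\Theta_0$ be the remaining part, where $t_1-t_2\ll K^2$. Then
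$$|\Theta_0|\lc H^{-1}\int_{t\ll H}u_t(\mathcal P+\mathcal R)\,dt.$$
The part with $\mathcal P$ is $\lc\mathcal N$, because each vector is counted for a set of $t$ of bounded measure. By \eqref{mix} the part with $\mathcal R$ has mean $\lc1$ and variance $\lc1/R$. This proves (c).

We have $\partial_tu_t=-u_tE_{31}$ and
\begin{equation}\label{sl2}
u_t^{-1}E_{33}u_t=E_{33}-tE_{31},\qquad u_t^{-1}E_{13}u_t=E_{13}+t(E_{33}-E_{11})-t^2E_{31}.
\end{equation}
So up to terms of the same shape, $E_{33}$ acts on $u_{t_1}\E_{t_1}\overline{u_{t_2}\E_{t_2}}$ as $t_1\partial_{t_1}+t_2\partial_{t_2}$. This field multiplies $e(t_1-t_2)$ by $2\pi i(t_1-t_2)$, and repeated integration by parts proves (b).

\emph{Step 3: the $L^2$-norm.} Write $\|\Theta_N\|_2^2$ as an integral over $t_1,\dots,t_4$. Fix $t_1$ and put $(x,y,z)=(t_2-t_1,t_3-t_1,t_4-t_1)$. Apart from $H^{-2}$ and the cutoffs $|x|\asymp|z-y|\asymp N$, the integrand is $e(\vartheta)\mathcal C$ with
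$$\vartheta=z-x-y,\qquad \mathcal C=\int_{\Gamma\backslash G}\E_{t_1}\cdot\overline{u_x\E_{t_2}}\cdot\overline{u_y\E_{t_3}}\cdot u_z\E_{t_4}.$$
Lie derivatives have mean zero. So by \eqref{sl2} the fields
$$\mathcal D_1=x\partial_x+y\partial_y+z\partial_z,\qquad \mathcal D_2=B^{-1}(x^2\partial_x+y^2\partial_y+z^2\partial_z)\quad(x,y,z\ll B,\ B\geq1)$$
turn $\mathcal C$ into sums of integrals of the same shape with bounded smooth coefficients.

Since $\mathcal D_1\vartheta=\vartheta$, we may insert a smooth cutoff $\vartheta\ll K$. Now consider a dyadic range $|y|\asymp N'\geq K^2$, and put $B=N+N'$, $N_0=\min(N,N')$. There $\mathcal D_2\vartheta=2xy/B+O(K)$ has size $\asymp N_0$, and $\mathcal D_2^k\vartheta\ll N_0$ for all $k\geq1$. An application of $\mathcal D_2$ to the cutoffs costs $O(N_0/K)$. So each integration by parts saves a factor $K$, and this range is negligible. The remaining set of $(t_1,x,y,\vartheta)$ has measure $\ll HNK^3$. On it we bound $\mathcal C$ by Cauchy--Schwarz and \eqref{pair}, which proves (a).
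\end{proof}

\section{Completion of the proof of Theorem \ref{thm2}}

\subsection{The mean square}
We show that
\begin{equation}\label{key}
\|F\E\|_2\lc1
\end{equation}
for $F\in\A(R,R^2)$ and admissible $\E$. An element $g\in\Omega=\Omega(h,R,R^2)$ sends $v$ to
$$v+(\alpha v_1+\tau v_2)(\kappa,1,0)+(\gamma v_1+\beta v_2)(0,0,1).$$
On the cone over \eqref{patch} it therefore fixes $x_1$, changes $x_2/x_3$ by $O(1)$, and multiplies $x_3$ by $1+O(1/R)$. So it preserves this cone up to constants, and $g\E$ is admissible with a weight that depends smoothly on $(\tau/h,\alpha/R,\beta/R,\gamma/R^2)$.

By Lemma \ref{basic}(a) we may thus assume $F\in\A(hR,R^2)$. By Sobolev's inequality in these four variables, $|g\E|^2$ is majorized, uniformly for $g\in\Omega$, by a bounded superposition of functions $|\E'|^2$ with $\E'$ admissible. Since $\|F\E\|_2=\|gF\cdot g\E\|_2$, it suffices to prove $\int\varrho|\E|^2\lc1$ for $\varrho=\Av|F|^2$, where $\Av$ is an average over $\Omega$ with non-negative weight.

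We insert Lemmas \ref{variance} and \ref{eis}. By Lemma \ref{eis}(b), $\int\varrho_X\Theta_N$ is negligible for $N\geq KX$. For $N<KX$ it is
$$\lc\Bigl(\frac RX\cdot\frac{N+R^{1/2}}R\Bigr)^{1/2}\lc1.$$
Next, $\int\varrho|\Theta'|\lc R^{1/6-1/2}$, and $\int\varrho\ll\|F\|_2^2\lc1$ by Lemma \ref{basic}(c).

It remains to treat $\int\varrho\,\mathcal N$. As $\Omega$ preserves the cone, it is enough to bound $\int|F|^2\mathcal N$. Let $P^1=P\cap{\rm SL}_3(\R)$ and $a_z=\diag(z^{-1/2},z^{-1/2},z)$. Unfolding gives
$$\int|F|^2\mathcal N\ll\frac1{RV^3}\int_{\eqref{patch}}\int_{0<z\ll K^2M}\int_{(\Gamma\cap P^1)\backslash P^1}|(l_uF)(pa_z)|^2dp\ z^2dz\,du.$$
By \eqref{taylor}, $l_uF\in\A(hR,R^2)$ up to a negligible error. After multiplication by a smooth cutoff to a dyadic range of $z$, its restriction to $P^+$ lies in the class $\A(hR,R^2)$ for the unitary representation $L^2((\Gamma\cap P^1)\backslash P^+,dp\,dz/z)$, uniformly in the range. By Lemma \ref{basic}(c) the whole expression is
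$$\lc\frac1{RV^3}\cdot\frac{R^3}{Q^2}\cdot M^3\lc1.$$
This proves \eqref{key}.

\subsection{The endgame}
Suppose that $\LL\geq K^{c}\B$ for a sufficiently large absolute constant $c$. Then \eqref{triv} gives $\Sm(M)\ll\LL/K$ for $M\leq\B^2$. For $\B^2\leq M\leq\sqrt C$, the determinant in \eqref{hankel} is $O(K^{-1/4}\LL^3)$ by \eqref{key}. Every term of this determinant other than $-\Sm(M)^3$ contains $\Sm(M/K)$ or $\Sm(M/K^2)$ as a factor. Hence
$$\Bigl(\frac{|\Sm(M)|}\LL\Bigr)^3\ll K^{-1/4}+\frac{|\Sm(M/K)|+|\Sm(M/K^2)|}\LL.$$
After at most $2/\eta$ applications we obtain $\Sm(M)\ll T^{-\eta'}\LL$ for all $M\leq\sqrt C$, with some $\eta'>0$ depending only on $\eta$. For large $T$ this contradicts \eqref{afe}, in which the range $M\leq1$ contributes $\lc1$.

Therefore $\LL\lc\B$, and \eqref{max} gives $L(1/2,f)\lc\B\asymp T^{2/3}T_0^{-1/24}$. This proves Theorem \ref{thm2}, and with it Theorem \ref{thm1}. \qed

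\begin{thebibliography}{GMW}

\bibitem[ALM]{ALM} K. Aggarwal, W. H. Leung, R. Munshi, \emph{Short second moment bound and subconvexity for ${\rm GL}(3)$ $L$-functions}, arXiv:2206.06517.

\bibitem[Ba]{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. \textbf{158} (2003).

\bibitem[BR]{BR} J. Bernstein, A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. \textbf{172} (2010).

\bibitem[Bl]{Bl} V. Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on ${\rm GL}(n)$}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[BB1]{BB1} V. Blomer, J. Buttcane, \emph{On the subconvexity problem for $L$-functions on ${\rm GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[BB2]{BB2} V. Blomer, J. Buttcane, \emph{Subconvexity for $L$-functions of non-spherical cusp forms on ${\rm GL}(3)$}, Acta Arith. \textbf{192} (2020).

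\bibitem[BJN]{BJN} V. Blomer, S. Jana, P. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. \textbf{172} (2023).

\bibitem[BD]{BD} J. Bourgain, C. Demeter, \emph{Decouplings for curves and hypersurfaces with nonzero Gaussian curvature}, J. Anal. Math. \textbf{133} (2017).

\bibitem[FLO]{FLO} B. Feigon, E. Lapid, O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[GMW]{GMW} L. Guth, D. Maldague, H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[HT]{HT} R. Howe, E.-C. Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[Ja1]{Ja1} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. \textbf{489} (2009).

\bibitem[Ja2]{Ja2} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

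\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981).

\bibitem[J]{J} S. Jana, \emph{The second moment of ${\rm GL}(n)\times{\rm GL}(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[JN]{JN} S. Jana, P. Nelson, \emph{Analytic newvectors for ${\rm GL}_n(\R)$}, arXiv:1911.01880.

\bibitem[KMS]{KMS} S. Kumar, K. Mallesham, S. K. Singh, \emph{Subconvex bound for ${\rm GL}(3)\times{\rm GL}(2)$ $L$-functions: ${\rm GL}(3)$-spectral aspect}, arXiv:2006.07819.

\bibitem[Li]{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem[MV]{MV} P. Michel, A. Venkatesh, \emph{The subconvexity problem for ${\rm GL}_2$}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[Ne]{Ne} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

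\bibitem[NV]{NV} P. Nelson, A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem[Ro]{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955).

\bibitem[Sh]{Sh} P. Sharma, \emph{Subconvexity for ${\rm GL}(3)\times{\rm GL}(2)$ $L$-functions in ${\rm GL}(3)$ spectral aspect}, arXiv:2010.10153.

\end{thebibliography}

\end{document}
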